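\documentclass[11pt]{article}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\eps}{\varepsilon}
\newcommand{\Prb}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\done}{\hfill$\blacksquare$\medskip}

\title{Clique subdivisions in graphs of girth six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we show that every graph with minimum degree at least $d$ and girth at least six contains a subdivision of a complete graph on $(1-o(1))d$ vertices. The constant $1$ is best possible. Mader asked whether girth five forces a subdivision of $K_{d+1}$, and K\"uhn and Osthus proved that girth fifteen does when $d$ is large. Our theorem answers Mader's question asymptotically for girth six, and hence for bipartite graphs. For girth five, and indeed for all $C_4$-free graphs, we obtain $(1/\sqrt2-o(1))d$ branch vertices. This replaces the small unspecified constant in a theorem of Liu and Montgomery by one within a factor $\sqrt2$ of optimal. The main ingredient is a way of joining all pairs of branch vertices by averaging single-commodity flows, without losing a constant factor.
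\end{abstract}

\section{Introduction}
A \emph{subdivision} of $K_r$ consists of $r$ \emph{branch vertices} and one path between each two of them, no path having an internal vertex on another. How large a clique subdivision is forced by a degree condition is a classical question. Bollob\'as and Thomason \cite{BT} and Koml\'os and Szemer\'edi \cite{KS} showed that average degree $d$ gives $\Omega(\sqrt d)$ branch vertices. The graph $K_{d,d}$ is too small to hold more.

A girth condition rules out such examples. Mader discovered that when the girth is large, the degree of the branch vertices is the only constraint left.

\begin{theorem}[Mader \cite{M98}]\label{thm:mader}
For each $d$, all graphs of minimum degree at least $d$ and sufficiently large girth contain a subdivision of $K_{d+1}$.
\end{theorem}

K\"uhn and Osthus showed that girth $15$ is enough for large $d$ \cite{KO02} and that girth $27$ is enough for all $d$ \cite{KO06}. Recently Theorem~\ref{thm:mader} was extended to induced subdivisions, again with an absolute bound on the girth, by Gir\~ao and Hunter \cite{GH} for large $d$ and by Kuang and Wang \cite{KW} for all $d\ge3$; see also \cite{HMMS}. Kuang and Wang also observed that the induced statement fails for girth six. For ordinary subdivisions no such obstruction is known, and the following question lies behind this line of work.

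\begin{problem}[Mader \cite{M99}]\label{prob}
Does every graph of minimum degree at least $d$ and girth at least five contain a subdivision of $K_{d+1}$?
\end{problem}

Girth five and six differ from all larger values. A graph of girth seven and minimum degree $d$ has $\Omega(d^3)$ vertices, far more than the $\binom{d+1}2$ paths to be found. A graph of girth six may have only about $2d^2$ vertices, and the neighbors of the branch vertices may already fill half of it. To our knowledge, only the order of magnitude was known in this range. After work of K\"uhn and Osthus \cite{KO04} and of Balogh, Liu and Sharifzadeh \cite{BLS}, Liu and Montgomery \cite{LM} proved that $C_4$-free graphs of average degree $d$ contain a clique subdivision of order $cd$, for a small unspecified constant $c>0$.

We determine the correct constant for girth six.

\begin{theorem}\label{thm:six}
For every $\zeta>0$ and all sufficiently large $d$, every graph $G$ with $\delta(G)\ge d$ and $g(G)\ge6$ contains a subdivision of a complete graph on at least $(1-\zeta)d$ vertices.
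\end{theorem}

This is asymptotically best possible, because a $d$-regular graph has no subdivision of $K_{d+2}$. The same proof comes within a factor $\sqrt2$ for girth five, even if triangles are allowed.

\begin{theorem}\label{thm:five}
For every $\zeta>0$ and all sufficiently large $d$, every $C_4$-free graph $G$ with $\delta(G)\ge d$ contains a subdivision of a complete graph on at least $(1/\sqrt2-\zeta)d$ vertices.
\end{theorem}

These results do not settle Problem~\ref{prob}. We obtain neither the exact value $d+1$ for girth six nor the constant $1$ for girth five.

Here is the idea for girth six. We first find a set $W$ in which any two equally large subsets of size up to about $d^2$ can be joined by disjoint paths. It contains a set $L$ of about $d^2$ or more vertices whose neighborhoods lie almost entirely in $W$. We take the branch vertices in $L$ and give each of them almost $d$ private neighbors, called \emph{ports}. One flow moves all ports into $L$. Then, for each branch vertex $x$, another flow brings all ports to the places reached from the ports of $x$. Every pair of branch vertices is served from both ends. Thus the first flow and the average of the others each need only half of the capacity, and together they form a fractional subdivision.

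Rounding this fractional subdivision requires a graph with $O(d^2)$ vertices, while the flows may have to travel arbitrarily far. We show that either the distant part of the graph can be replaced by a small well-connected piece attached by disjoint paths, or the graph has a large piece in which the branch vertices can be spread out.

The property of $W$ is a variant of the leanness introduced by Thomas \cite{Th}. Leaves of lean tree-decompositions were used under a minimum degree condition by Carmesin, Diestel, Hamann and Hundertmark \cite{CDHH}. Other borrowed ideas are credited where they appear.

\subsection{Applications}
Applying the two theorems to all subgraphs gives bounds on the degeneracy.

\begin{corollary}
Let $G$ have no subdivision of $K_r$. If $g(G)\ge6$, then $G$ is $(1+o(1))r$-degenerate. If $G$ is $C_4$-free, then it is $(\sqrt2+o(1))r$-degenerate.
\end{corollary}

A graph of average degree $d$ has a subgraph of minimum degree at least $d/2$. Hence, for large $d$, the best constant in the theorem of Liu and Montgomery lies between $0.35$ and $1+o(1)$.

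\begin{corollary}
Every $C_4$-free graph of average degree $d$ contains a subdivision of a complete graph on $(1/\sqrt8-o(1))d$ vertices.
\end{corollary}

Section~\ref{sec:prelim} fixes the parameters and collects tools. Section~\ref{sec:pieces} finds two kinds of well-connected pieces. Section~\ref{sec:round} turns fractional subdivisions into true ones, and Section~\ref{sec:embed} builds subdivisions in the pieces. Theorems~\ref{thm:six} and~\ref{thm:five} are deduced in Section~\ref{sec:main}, and we end with some remarks.

\paragraph{Notation.}
The order, minimum degree and girth of $G$ are $|G|$, $\delta(G)$ and $g(G)$. The number of neighbors of $v$ in a set $A$ is $d_A(v)$, and $N(A)$ is the set of vertices outside $A$ with a neighbor in $A$. For disjoint sets $A,B$, the number of edges between them is $e(A,B)$. For a function $f$ on vertices, $f(A)=\sum_{v\in A}f(v)$, and $\one_A$ is the indicator of $A$. A path may consist of a single vertex. Logarithms are to base $e$.

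\section{Preliminaries}\label{sec:prelim}
We prove both theorems together. Put $\sigma=1$ for Theorem~\ref{thm:six} and $\sigma=1/2$ for Theorem~\ref{thm:five}. If the theorem fails, then for some $0<\eps<10^{-3}$ there is a sequence of graphs $G$ satisfying its hypothesis, with $d\to\infty$, none of which has a clique subdivision of order at least $(\sqrt\sigma-11\eps)d$.

We fix this sequence for the rest of the paper. Asymptotic notation refers to it and is uniform over the vertices and sets under discussion. Implied constants may depend on $\eps$ and on the sequence. A set is \emph{bounded} if it has size $O(d^2)$, and \emph{large} if its size divided by $d^2$ tends to infinity. After passing to a subsequence, any given set is bounded or large. Put
\begin{gather*}
k=(\sigma-\eps)d^2,\qquad J=\lceil300\eps^{-2}\rceil,\qquad k'=k-k/J,\qquad \theta=d^{1.8},\qquad \eta=\eps^9,\\
t=\lfloor(\sqrt\sigma-10\eps)d\rfloor,\qquad s=\lfloor(\sqrt\sigma-2\eps)d\rfloor .
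\end{gather*}
Then $s\le(1-2\eps)d$, $s^2\le k'$, $t\le(1-8\eps)s$ and $s-t\ge7\eps d$. We shall reach a contradiction by finding a subdivision of $K_{t-o(d)}$ in $G$. The number of ports of a branch vertex will be $s$.

We start with a standard counting lemma.

\begin{lemma}\label{lem:count}
Let $X,Y$ be vertex sets in a graph, and suppose that any two vertices of $X$ have at most one common neighbor.
\begin{enumerate}
\item $\sum_{x\in X}d_Y(x)\le|Y|+\binom{|X|}2$.
\item If $d_Y(x)\ge r>0$ for all $x\in X$, then $|Y|\ge r^2|X|/(r+|X|)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\sum_{y\in Y}\binom{d_X(y)}2\le\binom{|X|}2$. Since $a\le1+\binom a2$ for integers $a\ge0$, this gives (i). With $m=\sum_{y\in Y}d_X(y)\ge r|X|$, convexity gives $m^2/|Y|\le m+|X|^2$, and (ii) follows.
\end{proof}

For $r=\Theta(d)$, part (ii) shows that $|X|/d\to\infty$ implies $|Y|\ge(1-o(1))r^2$, and that $|Y|\le(1-\Omega(1))r^2$ implies $|X|=O(d)$.

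In a family of sets with nonnegative weights, the \emph{load} of an element is the total weight of the members containing it. The \emph{co-load} of two distinct elements is the total weight of the members containing both. Besides Menger's theorem, the max-flow min-cut theorem and standard concentration inequalities, we use three known results.

\begin{theorem}[Kahn \cite{Kahn}]\label{thm:kahn}
For all $\ell$ and $\zeta>0$ there is $\zeta'>0$ with the following property. If a weighted family of nonempty sets of size at most $\ell$ has total weight $m$, loads at most $1$ and co-loads at most $\zeta'$, then it has at least $(1-\zeta)m$ pairwise disjoint members.
\end{theorem}

\begin{theorem}[Alon, Seymour and Thomas \cite{AST}]\label{thm:ast}
The vertex set of an $n$-vertex graph with no $K_h$ minor has a partition $A,C,A'$ with $e(A,A')=0$, $|A|,|A'|\le2n/3$ and $|C|\le h^{3/2}n^{1/2}$.
\end{theorem}

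\begin{theorem}[Robertson and Seymour {\cite[Section 5]{RS}}]\label{thm:rs}
Let $T$ be a set of $2p$ vertices in a graph with a given $K_h$ minor, where $h\ge3p$. Suppose there is no separation $(V_1,V_2)$ with $|V_1\cap V_2|<2p$ such that $T\subseteq V_1$ and some branch set lies in $V_2\setminus V_1$. Then, for every partition of $T$ into pairs, there are $p$ disjoint paths joining these pairs.
\end{theorem}

Flows that use each edge only lightly can be rounded. We therefore work with cuts in which edges may be cut cheaply.

\begin{definition}
Let $d^{0.6}\le D\le d^{0.7}$. A \emph{split} of a graph is a pair $\alpha=(A,A')$ of disjoint vertex sets, its \emph{sides}. Its \emph{separator} is the set $C$ of remaining vertices, and its \emph{order}, or \emph{$D$-order}, is
\[
|\alpha|=|C|+e(A,A')/D .
\]
For a second split $\beta=(B,B')$, put $\alpha^*=(A',A)$ and $\alpha\wedge\beta=(A\cap B,A'\cup B')$. We write $\alpha\le\beta$, and say that $\alpha$ is \emph{below} $\beta$, if $A\subseteq B$ and $A'\supseteq B'$.
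\end{definition}

The order is submodular:
\begin{equation}\label{eq:sub}
|\alpha\wedge\beta|+|\alpha^*\wedge\beta^*|\le|\alpha|+|\beta| .
\end{equation}
Indeed, the separators have the same total size on both sides. An edge counted once on the left crosses $\alpha$ or $\beta$. An edge counted twice joins $A\cap B$ to $A'\cap B'$, so it crosses both.

The next lemma says that a side of a cheap split is either tiny or larger than the separator. It is the main use of girth six. In a subgraph of $G$, call a vertex \emph{full} if its degree is at least $d_0=(1-\eps/4)d$.

\begin{lemma}\label{lem:moore}
Let $(A,A')$ be a split of a subgraph $\Gamma$ of $G$, of order at most $k+\eps d^2/4$. If $|A|\ge\theta$ and all vertices of $A$ are full, then $|A|\ge k+\eps d^2/2$.
\end{lemma}
\begin{proof}
We may assume $|A|\le d^2$. As $e(A,A')\le d^{2.7}$, at most $d^{1.75}$ vertices of $A$ have more than $d^{0.95}$ neighbors in $A'$. Let $A_0$ be the rest of $A$, and put $W=V(\Gamma)\setminus A'$ and $Z=W\setminus A_0$. Then $|A_0|\ge\theta/2$ and $|Z|\le(\sigma-3\eps/4+o(1))d^2$. Every vertex of $A_0$ has at least $d_0-o(d)$ neighbors in $W$. Since $2\sigma d_0^2\ge(2\sigma-\eps)d^2$, it suffices to prove $|W|\ge(2\sigma-o(1))d_0^2$.

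Lemma~\ref{lem:count} gives $|W|\ge(1-o(1))d_0^2$, which is enough if $\sigma=1/2$. Let $\sigma=1$. The same bound shows $|A_0|=\Omega(d^2)$. By Lemma~\ref{lem:count} again, only $O(d)$ vertices have $(1-5\eps/16)d$ or more neighbors in $Z$. So $\Gamma[A_0]$ has average degree $\Omega(d)$, and it has a subgraph $F$ of minimum degree $\Omega(d)$.

Each vertex of $F$ is joined by paths of length two to $\Omega(d^2)=\Omega(|F|)$ others. Let $j=\lceil\log\log d\rceil$. By averaging, there are distinct $u_1,\dots,u_j\in V(F)$ and a set $A_1\subseteq V(F)$ of size $|F|e^{-O(j)}\ge d^{1.5}$ such that every $u_i$ is joined to every vertex of $A_1$ by a path of length two. The set $A_2=\bigcup_iN_F(u_i)$ has size $\Omega(jd)$. By Lemma~\ref{lem:count}, for each of $A_1$ and $A_2$, at least $(1-o(1))d_0^2$ vertices of $W$ have a neighbor in it. A vertex with neighbors in both would lie on a closed walk of length five, which $g(G)\ge6$ forbids. Hence $|W|\ge(2-o(1))d_0^2$.
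\end{proof}

\section{Well-connected pieces of $C_4$-free graphs}\label{sec:pieces}
For the next two lemmas, let $\Gamma$ be a subgraph of $G$, and let $S$ be a set of vertices outside which all vertices of $\Gamma$ are full. One should think of $S$ as being joined up outside $\Gamma$.

\begin{definition}
A split is \emph{admissible} if one of its sides misses $S$. A \emph{lobe} is a split $(A,A')$ of order less than $k$ with $A\cap S=\varnothing$ and $|A|\ge\theta$. Two lobes $\alpha,\pi$ are \emph{opposed} if $\alpha\le\pi^*$. A lobe $\alpha$ is \emph{anchored} if every admissible split $\beta$ of order less than $k$ satisfies
\[
\min\{|\beta\wedge\alpha|,|\beta^*\wedge\alpha|\}\le|\beta| .
\]
\end{definition}

Admissible splits are closed under $*$ and $\wedge$. By Lemma~\ref{lem:moore}, the first side of a lobe has at least $k+\eps d^2/2$ vertices.

\begin{lemma}\label{lem:anchor}
Let $\alpha_0$ be an anchored lobe. Among all pairs $\alpha,\pi$ of opposed lobes below $\alpha_0$, suppose one is chosen with $|\alpha|$ minimum. Then $\alpha$ is anchored.
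\end{lemma}
\begin{proof}
Write $\pi=(P,P')$. Suppose that $\beta=(B,B')$ is admissible, $|\beta|<k$, and both $\beta\wedge\alpha$ and $\beta^*\wedge\alpha$ have order greater than $|\beta|$. Since $|P|>k+2\theta$, we may assume by symmetry that $|P\cap B|\ge\theta$. By \eqref{eq:sub}, the split $\gamma=\alpha^*\wedge\beta$ has order less than $|\alpha|$. Its first side contains $P\cap B$.

As $\alpha_0$ is anchored, one of $\gamma\wedge\alpha_0$ and $\gamma^*\wedge\alpha_0$ has order less than $|\alpha|$. The former would be a lobe opposed to $\alpha$, contrary to the choice of $\alpha$. So $\gamma_1=\gamma^*\wedge\alpha_0$ is a lobe with $\alpha\le\gamma_1\le\alpha_0$ and $|\gamma_1|<|\alpha|$, and its second side contains $P\cap B$.

By \eqref{eq:sub}, either $|\gamma_1\wedge\pi^*|\le|\gamma_1|$ or $|\gamma_1^*\wedge\pi|<|\pi|$. In the first case $\gamma_1\wedge\pi^*$, which has $\alpha$ below it, is a lobe opposed to $\pi$. In the second case $\gamma_1^*\wedge\pi$ is a lobe opposed to $\gamma_1$. Both contradict the choice of $\alpha$.
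\end{proof}

This yields the first kind of piece.

\begin{lemma}\label{lem:lean}
Let $\alpha_0$ be an anchored lobe and let $|\alpha_0|<h\le k$. There are lobes $\lambda=(L,L')\le\alpha_1\le\alpha_0$ of order less than $h$, with $\alpha_1$ anchored, such that the following hold for $W=V(\Gamma)\setminus L'$.
\begin{enumerate}
\item Every vertex of $L$ has fewer than $D$ neighbors in $L'$.
\item Every lobe $(P,P')\le\alpha_1$ has $|P\cap L'|<\theta$ or $|L\cap P'|<\theta$.
\item Every admissible split $\beta=(B,B')$ with $|\beta|<h$ has $\min\{|W\setminus B|,|W\setminus B'|\}\le|\beta|+\theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Among the anchored lobes below $\alpha_0$ of order less than $h$, let $\alpha_1$ have the smallest first side. By Lemma~\ref{lem:anchor},
\begin{equation}\label{eq:leaf}
\text{any two opposed lobes below $\alpha_1$ both have order at least $h$.}
\end{equation}
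Among the lobes below $\alpha_1$ of order less than $h$, let $\lambda=(L,L')$ minimize $|L|+|\lambda|$. A vertex violating (i) could be moved to the separator, so (i) holds.

Suppose that $\pi=(P,P')$ violates (ii). By \eqref{eq:sub}, either $\lambda\wedge\pi^*$ is a lobe of order at most $|\lambda|$ opposed to $\pi$, or $\lambda^*\wedge\pi$ is a lobe opposed to $\lambda$. Both contradict \eqref{eq:leaf}.

For (iii), we may assume that $\pi=\beta\wedge\alpha_1=(P,P')$ has order at most $|\beta|$. If $|P|<\theta$, then $W\setminus B'$ is disjoint from $P'$, so its size is at most $\theta+|\pi|$. Otherwise $\pi$ is a lobe. As $P\subseteq B$, it suffices to show that $|W\setminus P|\le|\pi|+\theta$.

If $|P\cap L'|<\theta$, this follows from $|W|\le|L|+|\lambda|\le|P|+|\pi|$. If $|P\cap L'|\ge\theta$, then \eqref{eq:leaf} shows that $\lambda^*\wedge\pi$ is not a lobe, so its order is at least $k>|\lambda|$. Hence $|\lambda\wedge\pi^*|<|\pi|$ by \eqref{eq:sub}. Now $W\setminus P$ is the union of the separator of $\lambda\wedge\pi^*$ and its first side $L\cap P'$, and $|L\cap P'|<\theta$ by (ii).
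\end{proof}

The paths that make $W$ well connected may leave $W$. The second kind of piece is only half as well connected, but it is so internally. Its construction combines Mader's argument for highly connected subgraphs \cite{M72} with a slowly varying threshold, as in \cite{KS}. Put
\[
\psi(x)=\eta\Bigl(1+\frac1{\log(e+x/d^2)}\Bigr),\qquad \phi(x)=x\psi(x).
\]
Since $\psi$ is decreasing with values in $[\eta,2\eta]$, we have $\phi(x+y)\le\phi(x)+2\eta y$ for $x,y\ge0$.

\begin{lemma}\label{lem:core}
Let $\Gamma$ be a subgraph of $G$. Let $R_0$ be a large set of vertices of degree at least $d-o(d)$ that is the first side of a split of order $o(|R_0|)$. Then there is $R\subseteq R_0$ with the following properties. Let $Z=\{v\notin R:d_R(v)\ge D\}$, and let $H$ be $\Gamma[R\cup Z]$ without the edges inside $Z$.
\begin{enumerate}
\item The split $(R,V(\Gamma)\setminus V(H))$ has order at most $k'+2\eta|R|$. Also $|R|\ge k+\eps d^2/2$, and all vertices of $R$ have degree at least $d-o(d)$ in $H$.
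\end{enumerate}
Moreover, let $(A,A')$ be a split of $H$ with separator $C$, and put $\mu=(1+2\eta)|C\cap R|+e_H(A,A')/D$.
\begin{enumerate}[start=2]
\item If $|A'\cap R|\ge\theta$, then $|A\cap Z|\le\mu+2\eta|A\cap R|$.
\item If $x=\min\{|A\cap R|,|A'\cap R|\}\ge\theta$, then $2\mu+|C\cap Z|\ge k'+x(\psi(x)-\psi(2x))$.
\end{enumerate}
\end{lemma}

We call $H$ a \emph{core}, with \emph{interior} $R$ and \emph{boundary} $Z$.

\begin{proof}
Let $b(R)$ be the least order of a split with first side $R$. Choose a minimal $R\subseteq R_0$ with $|R|\ge\theta$ and $b(R)\le k'+\phi(|R|)$; the set $R_0$ satisfies both conditions. With $O=V(\Gamma)\setminus V(H)$, we have $b(R)=|Z|+e(R,O)/D$.

If $b(R)\le k+\eps d^2/4$, the bound on $|R|$ is Lemma~\ref{lem:moore}. Otherwise it follows from $2\eta|R|\ge\eps d^2/4$. Removing from $R$ a vertex with $2D$ neighbors in $O$ would decrease $b(R)$ by at least $1$ and $\phi(|R|)$ by at most $2\eta$. So there is no such vertex, and (i) holds.

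If $R\subseteq A'$, then (ii) holds because each vertex of $A\cap Z$ sends at least $D$ edges to $A'$. Otherwise apply minimality to the split $(A'\cap R,A\cup O)$:
\begin{equation}\label{eq:min}
k'+\phi(|A'\cap R|)<|C\cap R|+|Z|-|A\cap Z|+\bigl(e_H(A,A')+e(A'\cap R,O)\bigr)/D .
\end{equation}
Comparing this with $b(R)\le k'+\phi(|R|)$ gives (ii).

For (iii), add \eqref{eq:min} to the same inequality with $A$ and $A'$ exchanged. With $r=|A\cap R|$ and $r'=|A'\cap R|$, this gives
\[
2k'+\phi(r)+\phi(r')<b(R)+2|C\cap R|+|C\cap Z|+2e_H(A,A')/D .
\]
Now use $b(R)\le k'+\phi(r+r')+2\eta|C\cap R|$ and $\phi(r)+\phi(r')-\phi(r+r')\ge x(\psi(x)-\psi(2x))$.
\end{proof}

\section{From flows to subdivisions}\label{sec:round}

\begin{definition}
A \emph{network} is a graph with a bounded vertex set $V$ and capacities $c:V\to[1,1+2\eta]$. For a split $\alpha=(A,A')$ with separator $C$, put $\|\alpha\|=c(C)+e(A,A')/D$. A function $\omega:V\to[0,1]$ is \emph{$m$-lean} if every split satisfies
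\[
\|\alpha\|\ge\min\{m,\ \omega(V\setminus A),\ \omega(V\setminus A')\}-o(d^2).
\]
\end{definition}

Leanness provides flows that are well spread out. Put $\tau=d^{-0.04}$.

\begin{lemma}\label{lem:flow}
Let $\omega$ be $m$-lean in a network, and let $0\le a,a'\le\omega$ with $a(V)\le m$. Suppose we are also given at most $d$ disjoint \emph{classes} of at most $d$ vertices, where any two vertices of a class have at most two common neighbors. Then there is a weighted family of paths, of total weight at least $\min\{a(V),a'(V)\}-o(d^2)$, such that:
\begin{enumerate}
\item the paths starting at $v$ have weight at most $a(v)$, those ending at $v$ have weight at most $a'(v)$, and the load of $v$ is at most $c(v)$;
\item all co-loads are at most $\tau$;
\item for each class $Q$ and vertex $v$, the paths that start in $Q$ and contain $v$ as a later vertex have weight at most $\tau$.
\end{enumerate}
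\end{lemma}
\begin{proof}
Consider flows with supplies $a$, demands $a'$, vertex capacities $c$ and edge capacities $1/D$. A minimum cut has value $a(A')+a'(A)+\|\alpha\|$ for some split $\alpha=(A,A')$. By leanness this is at least $\min\{a(V),a'(V)\}-o(d^2)$.

Take an acyclic maximum flow $f$, and let $f(v)$ be the total flow through $v$. Decompose it into paths by the rule that a path at $v$, whatever its history, moves to $u$ with probability $f(v,u)/f(v)$ and stops with the remaining probability.

Discard the paths with more than $\log d$ vertices, and those meeting a vertex $v$ with $f(v)<d^{-0.05}$. As $|V|=O(d^2)$, this loses weight $o(d^2)$. For a class $Q$, put $g_Q(v)=\sum_{u\in Q}f(u,v)$. Then
\[
\sum_vg_Q(v)^2\le2d/D+2d^2/D^2=O(d^{0.8}).
\]
Discard also the paths from $Q$ whose second vertex $v$ has $g_Q(v)>d^{-0.1}$. Over all classes this loses $O(d^{1.9})$. Clearly (i) holds.

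To prove (ii) and (iii), consider the paths of the decomposition that pass through a given vertex $u$, or that start in a given class $Q$. Keep those whose next vertex $v$ has $f(v)\ge d^{-0.05}$ and, in the case of a class, $g_Q(v)\le d^{-0.1}$. Let $g_i(v)$ be the weight of these paths that are at $v$ after $i$ further steps. Then $g_1\le d^{-0.05}f$. Since $g_{i+1}(v)=\sum_wg_i(w)f(w,v)/f(w)$, induction gives $g_i\le d^{-0.05}f$ for all $i$. Summing over $i\le\log d$ proves both statements.
\end{proof}

Next we show how to avoid a random set. A random set $Y$ is \emph{scattered} if $q(v):=\Prb(v\notin Y)\ge1/2$ for all $v$, and
\[
q(e):=\Prb(e\cap Y=\varnothing)=(1+o(1))\prod_{v\in e}q(v)
\]
for all sets $e$ of size at most any fixed $\ell$.

\begin{lemma}\label{lem:thin}
Consider a weighted family of nonempty subsets of a bounded set, with loads $O(1)$ and co-loads $o(1)$. Let $Y$ be scattered. With probability $1-o(1)$, the members disjoint from $Y$ can be given new weights such that the total weight drops by $o(d^2)$, the load of each $v$ grows by a factor of at most $1/q(v)$, and all co-loads are $o(1)$.
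\end{lemma}
\begin{proof}
Fix $\ell$ and discard the members of size greater than $\ell$, losing weight $O(d^2/\ell)$. Divide the weight of each remaining member $e$ disjoint from $Y$ by $q(e)$.

Conditional on $v\notin Y$, the new load of $v$ has mean equal to its old load divided by $q(v)$. Its variance is $o(1)$. Indeed, members meeting only in $v$ survive asymptotically independently, and the other pairs of members through $v$ contribute $o(1)$ by the co-load bound. In the same way, the total weight keeps its mean and has variance $o(d^4)$.

Hence, with probability $1-o(1)$, the total weight changes by $o(d^2)$ and the loads exceed the stated bounds by $o(d^2)$ in total. Remove this excess by decreasing weights. The co-loads grow by a factor that depends only on $\ell$. Finally, let $\ell\to\infty$ sufficiently slowly.
\end{proof}

The \emph{record} of a path is the set consisting of its internal vertices and one further element, the unordered pair of its ends.

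\begin{proposition}\label{prop:round}
In a network, let $X$ be a set of $t-o(d)$ vertices, any two of which have at most one common neighbor. Assume the following.
\begin{enumerate}[label=\textup{(\alph*)}]
\item There is a weighted family of paths, each joining two vertices of $X$, of total weight at least $\binom{|X|}2-o(d^2)$. In the family of their records, pairs have load at most $1$, vertices have load at most $1-\eps$, and all co-loads are $o(1)$.
\item There is a set $W$ for which $\frac12\one_W$ is $\Omega(d^2)$-lean. Each $x\in X$ has $\Omega(d)$ neighbors outside $X$ that have pairwise disjoint sets of $\Omega(d)$ neighbors in $W$.
\end{enumerate}
Then the network contains a subdivision of $K_{t-o(d)}$ with branch vertices in $X$.
\end{proposition}
\begin{proof}
We first set aside a reservoir. Shrink the disjoint sets in (b) to size at most $d$, and let $N_x$ be their union. Fix distinct $x,x'\in X$. By leanness and Menger's theorem, there are $\Omega(d^2)$ disjoint paths from $N_x$ to $N_{x'}$. As the network is bounded, $\Omega(d^2)$ of them have length $O(1)$ and avoid $X$. Extend each such path $P$ to a walk $xuPu'x'$, using the neighbors in (b). Call these the \emph{spare walks} of the pair. Each vertex is internal to at most $2d+1$ of them.

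Put each vertex in $Y$ independently with probability $\eps$. By the bounded differences inequality, with probability $1-e^{-\Omega(d)}$ every pair has $\Omega(d^2)$ spare walks with interior in $Y$.

Discard the paths in (a) with an internal vertex in $X$, losing weight at most $|X|$. Apply Lemma~\ref{lem:thin} to the records, and fix a set $Y$ for which both conclusions hold. All loads are now at most $1$, and records of size greater than $\ell$ have total weight $O(d^2/\ell)$. Theorem~\ref{thm:kahn}, applied for each fixed $\ell$, therefore gives internally disjoint paths joining all but $o(d^2)$ pairs of $X$, with interiors outside $X\cup Y$.

Take a maximal collection of spare walks for distinct remaining pairs, with disjoint interiors contained in $Y$. Each walk contains a path joining its pair. The union $Y_1$ of their interiors has size $o(d^2)$. If $x,x'$ are still not joined, then $\Omega(d^2)$ of their spare walks meet $Y_1$, and only $o(d^2)$ do so in $P$. So $x$ or $x'$ has $\Omega(d)$ neighbors in $Y_1$. By Lemma~\ref{lem:count}(ii), only $o(d)$ vertices of $X$ have this property. Omitting them leaves the required subdivision.
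\end{proof}

\section{Subdivisions in lobes and cores}\label{sec:embed}
The next proposition contains the averaging argument described in the introduction.

\begin{proposition}\label{prop:lobe}
Let $\Gamma$ be a network with an induced subgraph $\Gamma_0$ that is also a subgraph of $G$. Suppose any two vertices of $\Gamma_0$ have at most two common neighbors in $\Gamma$. Let $L\subseteq W\subseteq V(\Gamma_0)$ satisfy the following.
\begin{enumerate}
\item $|L|\ge k+\eps d^2/2$ and $|W\setminus L|\le k$.
\item Each vertex of $L$ has all its neighbors in $\Gamma_0$, and at least $(1-\eps/3)d$ of them in $W$.
\item $\one_W$ is $k$-lean in $\Gamma$.
\end{enumerate}
Then $\Gamma$ contains a subdivision of $K_{t-o(d)}$ with branch vertices in $L$.
\end{proposition}
\begin{proof}
Let $L^-$ be the set of vertices of $L$ with at least $\eps d/10$ neighbors in $L$. Since $(1-\eps/3-\eps/10)^2>1-\eps$, Lemma~\ref{lem:count} gives $|L\setminus L^-|=O(d)$. So $Z=W\setminus L^-$ is smaller than $L^-$.

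\begin{claim}\label{cl:ports}
There are a set $X\subseteq L^-$ of size $t$ and disjoint sets $T_x\subseteq(N(x)\cap W)\setminus X$ of size $s$, for $x\in X$. Moreover, each vertex of $X$ has at most two neighbors in $X$.
\end{claim}

We first find an edge $uv$ with $u\in L^-$ and $d_{L^-}(u)+d_{L^-}(v)\ge(1-\eps/3)d$. This is immediate if some $u\in L^-$ has no neighbor in $Z$. Otherwise, summing over edges $uv$ with $u\in L^-$ and $v\in Z$,
\[
\sum\frac1{d_Z(u)}=|L^-|>|Z|\ge\sum\frac1{d_{L^-}(v)} .
\]
So some such edge has $d_{L^-}(v)>d_Z(u)$, as required.

Choose disjoint sets $X_1\subseteq N(u)$ and $X_2\subseteq N(v)$ in $L^-\setminus\{u,v\}$, of total size $t$, and put $X=X_1\cup X_2$. Every vertex other than $u,v$ has at most one neighbor in each $X_i$. If $\sigma=1$, no such vertex has neighbors in both, since $G$ has no $5$-cycle. The claim then follows.

If $\sigma=1/2$, assign each such vertex with neighbors in both sets independently. It goes to its neighbor in $X_1$ with probability $|X_2|/t$, and otherwise to its neighbor in $X_2$. Each $x\in X$ loses at most $|X_1||X_2|/t\le t/4$ neighbors in expectation. By Chernoff's bound, there is an outcome in which each keeps at least $(1-\eps/3)d-t/4-o(d)>s$ neighbors in $W\setminus X$.\done

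Condition (b) of Proposition~\ref{prop:round} holds, using the neighbors of $x$ in $L\setminus X$. It remains to verify (a).

Let $T=\bigcup_xT_x$, so that $|T|=ts\le k$. Apply Lemma~\ref{lem:flow} with $a=\one_T$, $a'=\one_L$ and classes $T_x$, and discard the paths ending in $X$. Call the remaining paths \emph{entry paths}, and write $w(E)$ for the weight of an entry path $E$. Let $\nu_x(y)$ be the weight of the entry paths from $T_x$ to $y$. Then
\[
\sum_x\nu_x(L)\ge ts-o(d^2),\qquad \nu_x(L)\le s,\qquad \nu_x\le1,\qquad \nu_x(y)\le\tau\ \text{ for }y\notin T_x .
\]
The next claim spreads $t$ copies of $\nu_x$ over neighboring vertices.

\begin{claim}
For each $x\in X$ there are weights $g_x(y,z)\ge0$, for $y\in L$ and $z\in N(y)\cap W$, with sum at least $t\nu_x(L)-o(d^2)$, such that
\[
g_x(y,z)\le\nu_x(y)\log d,\qquad \sum_zg_x(y,z)\le t\nu_x(y),\qquad a_x(z):=\sum_yg_x(y,z)\in\{0\}\cup[\sqrt\tau,1].
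\]
\end{claim}

It suffices to achieve $a_x\le1$, since dropping all $z$ with $a_x(z)<\sqrt\tau$ loses $o(d^2)$. This is a bipartite flow problem. A minimum cut is given by a subset $M$ of the support of $\nu_x$ and a set $Q\subseteq W$. Its value is
\[
t\nu_x(L\setminus M)+|Q|+\sum_{y\in M}\nu_x(y)\,d_{W\setminus Q}(y)\log d .
\]
By minimality each $y\in M$ has $d_{W\setminus Q}(y)\le t/\log d$, and hence $d_Q(y)\ge(1-\eps/2)d$.

If $|M|\ge d\log d$, then Lemma~\ref{lem:count} gives $|Q|\ge ts\ge t\nu_x(M)$. Otherwise $\nu_x(M\setminus T_x)\le\tau d\log d=o(d)$. The neighborhoods of the vertices of $M\cap T_x$ meet only in $x$, so $|Q|\ge t|M\cap T_x|\ge t\nu_x(M)-o(d^2)$. In both cases the cut has value at least $t\nu_x(L)-o(d^2)$.\done

For each $x\in X$, apply Lemma~\ref{lem:flow} with $a=\one_T$, $a'=a_x$ and the same classes. This gives \emph{transit paths} $P$ with weights $w_x(P)$. Suppose that $P$ runs from $T_{x'}$ to $z$, where $x'\ne x$, and that $E$ is an entry path from $T_x$ to a neighbor $y$ of $z$. Form the walk that starts at $x'$, follows $P$, steps from $z$ to $y$, follows $E$ backwards and ends at $x$. Give it the weight
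\begin{equation}\label{eq:weight}
\frac1{2s}\cdot w_x(P)\cdot\frac{g_x(y,z)}{a_x(z)}\cdot\frac{w(E)}{\nu_x(y)} .
\end{equation}
The total weight is at least $\sum_x(t\nu_x(L)-o(d^2))/(2s)\ge t^2/2-o(d^2)$. The walks from $x'$ to $x$ have weight at most $|T_{x'}|/(2s)=1/2$, so every pair has load at most $1$.

For given $x$, the walks using $P$ have total weight at most $w_x(P)/(2s)$. The walks using $E$ have total weight at most $t\,w(E)/(2s)$. Thus transit paths and entry paths each contribute at most $c(v)t/(2s)$ to the load of a vertex $v$. This load is therefore at most $(1+2\eta)t/s\le1-\eps$.

Finally we bound the co-loads.
\begin{itemize}
\item Walks on which two given vertices both lie in $P$, or both lie in $E$, have weight $O(\tau)$ by Lemma~\ref{lem:flow}(ii).
\item The weight \eqref{eq:weight} is at most $w_x(P)w(E)\log d/(2s\sqrt\tau)$, and $E$ determines $x$. So the walks with one given vertex in $P$ and another in $E$ have weight $O(\log d/(s\sqrt\tau))$.
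\item The walks of a given pair with a given vertex in $P$ have weight $O(1/s)$.
\item Consider the walks from $x'$ to $x$ that use a given entry path $E$, ending at $y$. The transit paths of positive length from $T_{x'}$ to $z$ have weight at most $\tau\le\sqrt\tau\,a_x(z)$ whenever $a_x(z)>0$. They contribute at most $\sqrt\tau\,t\,w(E)/(2s)$. Since $y$ has at most one neighbor in $T_{x'}$, transit paths of length zero contribute at most $w(E)\log d/(2s)$. Summing over all $E$ through a given vertex gives $o(1)$.
\end{itemize}
Replace each walk by a path with the same ends contained in it. This increases no load or co-load, so Proposition~\ref{prop:round} applies.
\end{proof}

We turn to cores that are big enough for the branch vertices to be spread out. Let $H$ be a core with interior $R$ and boundary $Z$, and suppose $n=|R|\ge\eps^{-5}d^2$. Then $|Z|\le\eps n/4$. For each $y\in R$, fix a set $N^+(y)$ of $\lceil(1-\eps)d\rceil$ neighbors in $H$, and put $N^-(x)=\{y\in R:x\in N^+(y)\}$. Given $\Delta\ge2$, let
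\[
I=\{x:|N^-(x)|>\Delta d\},\qquad X^*=\{x:s\le|N^-(x)|\le\Delta d\}.
\]
If $|I|<d$, then Lemma~\ref{lem:count}(i) gives
$(1-\eps)dn\le(n+d^2)+(1+\eps/4)ns+\Delta d|X^*|$, and so
\begin{equation}\label{eq:many}
|X^*|\ge\eps n/(2\Delta).
\end{equation}
In that case we use the following \emph{random choice}. Fix an $s$-subset of $N^-(x)$ for each $x\in X^*$. Pick $x_1,\dots,x_t\in X^*$ uniformly and independently, and let $T_i$ be the subset fixed for $x_i$. For distinct vertices $u,v$,
\begin{equation}\label{eq:prob}
\Prb(v\in T_i)\le d/|X^*|,\qquad \Prb(u,v\in T_i)\le1/|X^*| .
\end{equation}
The vertices of $T_i$ are the \emph{ports} of $x_i$. A port is \emph{private} if it lies in no other $T_j$ and is none of $x_1,\dots,x_t$.

\begin{proposition}\label{prop:medium}
A core whose interior is bounded and has size at least $\eps^{-5}d^2$ contains a subdivision of $K_{t-o(d)}$.
\end{proposition}
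\begin{proof}
Make $H$ a network with capacity $1+2\eta$ on $R$ and $1$ on $Z$. We check that the constant function $1/2$ is $(k'/2)$-lean. If both sides of a split $\alpha=(A,A')$ have at least $\theta$ vertices in $R$, use Lemma~\ref{lem:core}(iii). If neither does, the separator has at least $n-2\theta$ vertices. If only $A'$ does, then Lemma~\ref{lem:core}(ii) gives $|V(H)\setminus A'|\le2\|\alpha\|+2\theta$.

Let $\rho=\eps/100$ and $\Delta=3/\rho$. If $|I|<d$, use the random choice; here $|X^*|\ge d^2/\rho$ by \eqref{eq:many}. If $|I|\ge d$, take distinct $x_1,\dots,x_t\in I$. The sets $N^-(x_i)$ then have disjoint subsets of size at least $(\Delta-2)d$ that avoid all $x_j$. Let $T_i$ be a uniformly random $s$-subset of the $i$th one.

In both cases the pairs $(x_i,T_i)$ are independent. The union of any $t-2$ of the sets $T_i$ is scattered and contains each vertex with probability at most $\rho$. For the random choice this follows from \eqref{eq:prob}, since $\Prb(T_i\cap e\ne\varnothing)=\sum_{v\in e}\Prb(v\in T_i)-O(d^{-2})$ for $e$ of fixed size.

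Call $i$ \emph{good} if all but at most $2\rho s$ ports in $T_i$ are private. If $|I|\ge d$, every index is good. In the random choice, $x_i$ is repeated with probability $O(1/d)$. Otherwise the other indices independently spoil at most two ports each, and at most $\rho s+O(1)$ in expectation altogether. So $i$ is good with probability $1-o(1)$.

Fix $i<j$ and condition on $(x_i,T_i)$ and $(x_j,T_j)$. Attach to each port $u\in T_i$ a set of $s$ vertices of $N^+(u)\setminus\{x_i\}$. These sets are disjoint. Let $a$ equal $1/2$ on their union and $0$ elsewhere, and define $a'$ from $T_j$ in the same way. As $s^2\le k'$, Lemma~\ref{lem:flow} gives paths of total weight $s^2/2-o(d^2)$. Each is attached to a port of $x_i$ and a port of $x_j$, and each port carries weight at most $s/2$.

We apply Lemma~\ref{lem:thin} with $Y=\bigcup_{l\ne i,j}T_l$. To preserve the bound at the ports, we first create $s$ new elements for each port. We add to each path one new element for each of its two ports, dividing its weight equally among the $s^2$ choices. The new elements never belong to $Y$, and they have load at most $1/2$ and co-loads $O(1/s)$. So, with probability $1-o(1)$, we obtain paths avoiding $Y$ of total weight $s^2/2-o(d^2)$. Their loads are at most $(1+2\eta)/(1-\rho)$, their co-loads are $o(1)$, and each port still carries weight at most $s/2$.

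Fix an outcome in which this succeeds for all but $o(d^2)$ pairs and all but $o(d)$ indices are good. For each successful pair of good indices, discard the paths that meet $T_i\cup T_j\cup\{x_i,x_j\}$ or are attached to a port that is not private. Weight at least $(1-5\rho)s^2/2$ remains. Extend these paths through their ports to $x_i$ and $x_j$, and scale their total weight to $1$.

The pair now puts load at most $(1+\eps)/s$ on its own private ports, none on other ports, and at most $2(1+\eps)/s^2$ on any other vertex. Summed over pairs, the loads are at most $(1+\eps)t/s\le1-\eps$. Two vertices that are not ports have co-load $\binom t2\cdot o(d^{-2})=o(1)$. Every co-load involving a port or a pair is $O(1/d)$. So Proposition~\ref{prop:round}(a) holds for $X=\{x_i:i\text{ good}\}$. Condition (b) holds with $W=V(H)$, using the private ports.
\end{proof}

A large core is a sublinear expander, and no flows are needed. The argument below for many vertices of high degree in Case~1 follows Liu and Montgomery \cite{LM}.

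\begin{proposition}\label{prop:large}
A core whose interior is large contains a subdivision of $K_{t-o(d)}$.
\end{proposition}
\begin{proof}
We first show that
\begin{equation}\label{eq:expand}
|N_H(A)|=\Omega\Bigl(\frac{|A|}{\log^2(e+|A|/d^2)}\Bigr)\qquad\text{whenever } d^{1.9}\le|A|\le|H|/2 .
\end{equation}
Let $C=N_H(A)$ and $A'=V(H)\setminus(A\cup C)$. We may assume $|C|\le|A|/10$. Then $|A'\cap R|\ge|H|/3$, and Lemma~\ref{lem:core}(ii) gives $|A\cap R|\ge|A|/2$. Lemma~\ref{lem:core}(iii) now gives $3|C|\ge k'+x(\psi(x)-\psi(2x))$ with $|A|/2\le x\le|A|$. For $x\le d^2$ the first term suffices. For $x\ge d^2$ we have $\psi(x)-\psi(2x)\ge\eta/(5\log^2(e+2x/d^2))$. This proves \eqref{eq:expand}.

\medskip\noindent\textbf{Case 1. $\log n\le\log^3d$.}

\medskip\noindent Put $m=\log(n/d^2)$, which tends to infinity, and $\Delta=m^8$.

\begin{claim}\label{cl:connect}
Every set $Y$ of at most $2m^4d^2$ vertices lies in a set $Y^+$ of at most $m^7d^2$ vertices with the following property. In $H-Y^+$, any two sets of size at least $\eps d^2/4$ are joined by a path of length at most $m^4-4$.
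\end{claim}

By \eqref{eq:expand}, there is $\xi=\Theta(m^{-2})$ such that $|N(A)|\ge\xi|A|$ throughout the stated range. Let $A_0$ be a largest set disjoint from $Y$ with $|A_0|\le|H|/2$ and $|N(A_0)\setminus Y|\le\xi|A_0|/2$. Then $|A_0|=O(m^6d^2)$. Put $Y^+=Y\cup A_0$.

Every set $A$ outside $Y^+$ with $|A|\le|H|/2$ has $|N(A)\setminus Y^+|\ge\xi|A|/2$. For $|A|\le|H|/3$ this follows from the choice of $A_0$, and for larger $A$ from $|Y^+|=o(\xi|H|)$. So the balls in $H-Y^+$ around the two sets exceed $|H|/2$ vertices after $O(m^3)$ steps.\done

Suppose first that $|I|\ge d$, and take $X\subseteq I$ of size $t$. Take a maximal family of internally disjoint paths of length at most $m^4$ that join distinct pairs of $X$ and have no internal vertex in $X$. Let $Y$ consist of $X$ and their vertices. By Lemma~\ref{lem:count}(i), all but $o(d)$ vertices $x\in X$ have $|N^-(x)\setminus Y|\ge\Delta d/2$. For such $x$, the sets $N^+(u)$ with $u\in N^-(x)\setminus Y$ cover at least $\Delta d^2/4\ge|Y^+|+d^2$ vertices. By Claim~\ref{cl:connect} and maximality, any two such vertices $x$ are joined by a path of the family.

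Now suppose that $|I|<d$, and use the random choice. By \eqref{eq:many} and \eqref{eq:prob}, with probability $1-o(1)$ the $x_i$ are distinct and only $o(d^2)$ ports fail to be private, counted with multiplicity. Put
\[
N_i=\bigcup_{u\in T_i}N^+(u)\setminus(I\cup\{x_i\}),\qquad f(y)=|\{i:y\in N_i\}| .
\]
Then $|N_i|\le d^2$ and $\Prb(y\in N_i)\le\Delta d^2/|X^*|=O(\Delta^2e^{-m})$. So we may fix an outcome as above in which also $\sum_yf(y)^2=O(d^3+\Delta^2e^{-m}d^4)=o(d^4/m^7)$.

Take a maximal family of internally disjoint paths of length at most $m^4$ joining distinct pairs $x_i,x_j$. We require such a path to use one private port of $x_i$, one private port of $x_j$, and no other port or branch vertex. Let $Y$ consist of these paths, all ports and all $x_i$. By the Cauchy--Schwarz inequality, $\sum_i|N_i\cap Y^+|=f(Y^+)=o(d^3)$.

Hence all but $o(d)$ indices $i$ have $|N_i\cap Y^+|\le\eps d^2/4$ and at least $s-t-\eps d\ge\eps d$ unused private ports. These ports have at least $\eps d^2/2$ neighbors in $N_i$, and so at least $\eps d^2/4$ neighbors outside $Y^+$. By Claim~\ref{cl:connect} and maximality, any two such $x_i$ are joined.

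\medskip\noindent\textbf{Case 2. $\log n>\log^3d$.}

\medskip\noindent By \eqref{eq:expand} and Theorem~\ref{thm:ast}, $H$ has a $K_{d^3}$ minor. Let $I'$ be the set of vertices of degree greater than $d^3$ in $H$. If $|I'|\ge d$, take $X\subseteq I'$ of size $t$. Otherwise apply \eqref{eq:many} with $\Delta=d^2$. At most $d^2$ vertices have two neighbors in $I'$, and balls of radius $2\log d$ in $H-I'$ have at most $d^{7\log d}$ vertices. So we can greedily choose a set $X\subseteq X^*\setminus I'$ of $t$ vertices, each with at most one neighbor in $I'$, at pairwise distance greater than $2\log d$ in $H-I'$.

Discard the branch sets of the minor that meet $X$, and replace each vertex of $X$ by $t-1$ copies with the same neighbors outside $X$. If Theorem~\ref{thm:rs} applies to the set of all copies, it gives a subdivision of $K_t$ in $H$. So suppose there is a separation $(V_1,V_2)$ as in that theorem.

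Let $A$, $C$ and $A'$ be the sets of vertices of $H-X$ in $V_1\setminus V_2$, $V_1\cap V_2$ and $V_2\setminus V_1$. Every branch set missing $C$ lies in $A'$, so $|A'|\ge d^3/2$. As $|C\cup X|\le2d^2$, \eqref{eq:expand} shows that $|A|=O(d^2)$. Let $X'$ be the set of vertices of $X$ with a copy in $V_1\setminus V_2$. Then $|C|<(t-1)|X'|$, and all neighbors of $X'$ lie in $A\cup C\cup X$. In particular $X'$ is nonempty and misses $I'$. So $|I'|<d$, and $X$ was chosen greedily.

Some $x\in X'$ has fewer than $t-1$ vertices of $C$ within distance $\log d$ in $H-I'$. For $i\le\log d$, let $A_i$ be the ball of radius $i$ around $x$ in $H-I'-C$. Then $A_i\subseteq A\cup\{x\}$. Since $|N^-(x)|\ge s$, we have $|A_2|\ge\eps d^2$. For $i+1\le\log d$, all but $2d$ vertices of $N_H(A_i)$ lie in $A_{i+1}$. So \eqref{eq:expand} gives $|A_{i+1}|\ge(1+\Omega(1))|A_i|$ for $2\le i\le\log d-1$. This contradicts $|A|=O(d^2)$.
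\end{proof}

\section{Proof of Theorems \ref{thm:six} and \ref{thm:five}}\label{sec:main}
We apply Lemma~\ref{lem:lean} with increasing thresholds and look at the last lobe that is large. A core in this lobe either contains the subdivision, or can stand in for the rest of the graph as seen from the next lobe.

\begin{proof}
Put $V=V(G)$, $D_1=d^{0.7}$ and $h_j=jk/J$ for $0\le j\le J$. We begin with $\Gamma=G$, $S=\varnothing$ and $D_1$-orders. The split $\alpha_0=\lambda_0=(L_0,L_0')=(V,\varnothing)$ is an anchored lobe of order $0$. For $j=1,\dots,J$, apply Lemma~\ref{lem:lean} to $\alpha_{j-1}$ and $h_j$. This gives $\lambda_j=(L_j,L_j')\le\alpha_j\le\alpha_{j-1}$. Put $W_j=V\setminus L_j'$.

If $V$ is bounded, then Proposition~\ref{prop:lobe} applies to $\Gamma=\Gamma_0=G$ with unit capacities, $L=L_J$ and $W=W_J$. So assume $V$ is large, and let $j$ be the largest index such that $L_j$ is large. By Lemma~\ref{lem:lean}(iii), or trivially if $j=0$,
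\begin{equation}\label{eq:block}
\begin{minipage}{0.8\textwidth}
every split of $G$ with more than $k+\theta$ vertices of $W_j$ on each side has $D_1$-order at least $h_j$.
\end{minipage}
\end{equation}

If $j=J$, put $(U,U')=(\varnothing,V)$. If $j<J$, put $U=L_{j+1}$, which is bounded, and let $U'$ be the set of vertices of $L_{j+1}'$ with fewer than $D_1$ neighbors in $U$. Let $Z_U$ be the separator of $(U,U')$. For $j<J$ we have
\begin{equation}\label{eq:U}
|Z_U|+e(U,U')/D_1<h_{j+1}.
\end{equation}

Put $D=D_1/\min\{\log d,\sqrt{|L_j|}/d\}$, so that $d^{0.6}\le D=o(D_1)$. The set $R_0=L_j\cap U'$ is large, and its vertices have degree at least $d-D_1$ in $G-U$. The split $(R_0,L_j'\setminus U)$ of $G-U$ has $D$-order at most $2k+kD_1/D=o(|R_0|)$. So Lemma~\ref{lem:core} gives a core $H$ in $G-U$, with interior $R\subseteq R_0$ and boundary $Z$.

If $R$ is large, we are done by Proposition~\ref{prop:large}. So assume $R$ is bounded. By Lemma~\ref{lem:core}(i), $V(H)$ is bounded and
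\begin{equation}\label{eq:leak}
e\bigl(R,V\setminus(U\cup V(H))\bigr)=O(d^2D)=o(d^2D_1).
\end{equation}

\medskip\noindent\textbf{Case 1. $j=J$.}

\medskip\noindent By \eqref{eq:block}, the split $(R,V\setminus V(H))$ has $D_1$-order at least $k$, and hence $D$-order at least $k$. Lemma~\ref{lem:core}(i) gives $2\eta|R|\ge k/J$. So $|R|\ge\eps^{-5}d^2$, and Proposition~\ref{prop:medium} applies.

\medskip\noindent\textbf{Case 2. $j<J$.}

\begin{claim}
There is a family of at most $k'$ disjoint $Z_U$--$Z$ paths in $G-U-R$ whose set $S$ of initial vertices satisfies $|Z_U\setminus S|\le2k/J$.
\end{claim}

Here a $Z_U$--$Z$ path meets $Z_U$ only in its first vertex and $Z$ only in its last. Let $C$ be a smallest set meeting all such paths in $G-U-R$. Let $A$ consist of $U$ and all vertices reachable from $Z_U\setminus C$ in $G-U-R-C$, and put $A'=V\setminus(A\cup C)$. Then $R\subseteq A'$ and $A\cap Z=\varnothing$. Every edge between $A$ and $A'$ either joins $U$ to $U'$ or is counted in \eqref{eq:leak}.

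We have $|U\setminus W_j|<\theta$. For $j=0$ this is trivial. For $j\ge1$ it follows from Lemma~\ref{lem:lean}(ii), because $\lambda_{j+1}\le\alpha_j$ and $L_j\cap L_{j+1}'$ is large. Both $U$ and $R$ have at least $k+\eps d^2/2$ vertices. So \eqref{eq:block} gives
\[
|C|+e(U,U')/D_1\ge h_j-o(d^2).
\]
With \eqref{eq:U}, this yields $|C|\ge|Z_U|-k/J-o(d^2)$. Also $|Z_U|<k'+k/J$. The claim follows from Menger's theorem.\done

Delete $Z_U\setminus S$. Then repeatedly delete any vertex of $U$ with at least $\eps d/8$ deleted neighbors. Fewer than $z=\lceil2k/J\rceil$ vertices of $U$ are deleted. Otherwise the first $z$ of them would each have $\eps d/8$ neighbors in a set of size $2z$. Lemma~\ref{lem:count} would give $2z\ge(1-o(1))\eps^2d^2/64$, contrary to the choice of $J$.

Let $U_1$ be the rest of $U$, and let $\Gamma_0$ be $G[U_1\cup S]$ without the edges inside $S$. By Lemma~\ref{lem:lean}(i), the vertices of $U_1$ have degree at least $d-D_1-\eps d/8$ in $\Gamma_0$, so they are full. From now on we use $D$-orders. With respect to $\Gamma_0$ and $S$, the split $(U_1,\varnothing)$ is a lobe of order $|S|<k$. It is anchored, because $\beta\wedge(U_1,\varnothing)=\beta$ whenever the first side of $\beta$ misses $S$. Apply Lemma~\ref{lem:lean} to it with $h=k$, obtaining sets $L\subseteq W$.

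Let $\Gamma$ be obtained from the union of $\Gamma_0$, $H$ and the paths of the claim by contracting each of these paths to one vertex. Thus $\Gamma$ consists of $\Gamma_0$ and $H$ glued along $S$, which we now regard as a subset of $Z$. Give capacity $1+2\eta$ to the vertices of $R$ and capacity $1$ to all others.

\begin{claim}
$\one_W$ is $k$-lean in the network $\Gamma$.
\end{claim}

Let $\alpha=(A,A')$ be a split of $\Gamma$ with separator $C$ and $\|\alpha\|<k-\theta$. Define $\mu$ as in Lemma~\ref{lem:core} for the restriction of $\alpha$ to $H$, and put $\mu'=\mu+|(C\cap Z)\setminus S|$. This is the part of $\|\alpha\|$ that arises outside $\Gamma_0$.

At least one side of $\alpha$ has $\theta$ or more vertices in $R$. If only $A'$ does, then $|S\cap A|\le\mu'+\theta$ by Lemma~\ref{lem:core}(ii). If both do, then Lemma~\ref{lem:core}(iii) and $|S|\le k'$ give
\[
2\mu'\ge k'-|C\cap S|\ge|S\cap A|+|S\cap A'| .
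\]
So in all cases we may assume by symmetry that $|S\cap A|\le\mu'+\theta$. Then $(A\cap U_1,A'\cap V(\Gamma_0))$ is an admissible split of $\Gamma_0$, of order at most
\[
\|\alpha\|-\mu'+|S\cap A|\le\|\alpha\|+\theta<k .
\]
Lemma~\ref{lem:lean}(iii) gives $\min\{|W\setminus A|,|W\setminus A'|\}\le\|\alpha\|+2\theta$.\done

Every edge of $H$ meets $R$, so $\Gamma_0$ is induced in $\Gamma$. Two vertices of $\Gamma_0$ have at most one common neighbor in $\Gamma_0$ and at most one in $R$. Conditions (i) and (ii) of Proposition~\ref{prop:lobe} follow from Lemmas~\ref{lem:moore} and~\ref{lem:lean}(i). So $\Gamma$ contains a subdivision of $K_{t-o(d)}$ with branch vertices in $L\subseteq U_1$. The contracted vertices have degree at most two in it, and restoring the contracted paths gives a subdivision in $G$.

In every case $G$ contains a subdivision of $K_{t-o(d)}$. This contradicts the choice of $G$ in Section~\ref{sec:prelim}, and proves both theorems.
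\end{proof}

\section{Concluding remarks}
The absence of triangles and $5$-cycles is used only in Lemma~\ref{lem:moore} and Claim~\ref{cl:ports}. The factor $\sqrt2$ in Theorem~\ref{thm:five} comes from the former. For general $C_4$-free graphs that lemma cannot be improved, since polarity graphs of projective planes have only $(1+o(1))d^2$ vertices. To reach the constant $1$ for all $C_4$-free graphs, one would have to route through a set $L$ that may be smaller than the set of ports.

An exact result for girth six meets a different difficulty. In a $d$-regular graph, a subdivision of $K_{d+1}$ uses every edge at its branch vertices. Our rounding needs spare ports and gives up $o(d)$ branch vertices. The following special case of Problem~\ref{prob} seems the natural next step.

\begin{problem}
For large $d$, does every graph of minimum degree at least $d$ and girth at least six contain a subdivision of $K_{d+1}$?
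\end{problem}

\end{document}
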